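\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\cal K}}
\newcommand{\En}{\mathfrak{Endo}}
\newcommand{\dd}{{\bf d}}

\begin{document}

\title{Tempered representations of $SO(2n+1)$:\\ the involution in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\medskip

In this article $F$ is a $p$-adic field, with no condition on $p$, and $G_{iso}$, $G_{an}$ are the split and the non-split form of $SO(2n+1)$ over $F$. Our starting point is a theorem of Waldspurger, valid for $p>6n+4$. A unipotent class $\lambda$ of $Sp(2n;\C)$ and two commuting elements $s,h$ of square $1$ in its centralizer define an endoscopic combination $\Pi(\lambda,s,h)$ of tempered representations of unipotent reduction. Apply the Aubert--Zelevinsky involution and restrict to the reductive quotients of the maximal compact subgroups. Then the exchange of $s$ and $h$ becomes Lusztig's involution, which passes from unipotent characters to character sheaves. This is Theorem 2.7 of \cite{W1}. Its hypothesis is proved in \cite{W2}, and its cuspidal part goes back to \cite{MW1}.

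The introduction of \cite{W1} leaves open what the involution should be for tamely ramified parameters, a case studied by M\oe glin \cite{M} from the point of view of stability. The later work of Ciubotaru \cite{Ci} and of Aubert, Ciubotaru and Romano \cite{ACR1,ACR2} varies the group but stays with unipotent representations. Here we keep the group and treat all tempered representations, of any depth and for any $p$. We also keep the whole restriction to a compact subgroup, and not only the part seen by its reductive quotient.

For a ramified parameter, $\lambda$ denotes the restriction to $I\times SL(2;\C)$, where $I$ is the inertia group. The image $s$ of Frobenius only normalizes $\lambda$, while $h$ centralizes it, so the two cannot be exchanged as they stand. We therefore give them degrees: an element of $Sp(2n;\C)$ has degree $j$ if it acts on $\lambda$ as the $j$-th power of Frobenius. In 1.3 we define a set $\En(m,k)$ of triples $(\lambda,s,t)$ in which $s$ and $t$ commute and have degrees $m\geq1$ and $k$. The pair $(\lambda,s)$ is a tempered parameter over the unramified extension $F_m$ of degree $m$, with packet $\{\pi(\lambda,s,\epsilon)\}$. The usual endoscopic triples form $\En(1,0)$.

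The compact subgroups have a parallel description. Their finite quotients come from algebraic groups ${\bf K}$ over the residue field, with Frobenius $\sigma$. A representation over $F_m$, together with an action of $\sigma^k$, has a restriction $Res$ which is a function of commuting pairs $(x,y)\in{\bf K}\sigma^m\times{\bf K}\sigma^k$, cf. 1.2. The group $GL(2;\Z)$ acts on commuting pairs on both sides.

\stm{Theorem A}{For $(\lambda,s,t)\in\En(m,k)$ and $\epsilon$ fixed by $t$, the representation $\pi(\lambda,s,\epsilon)$ has a canonical unitary extension $\tilde\pi(\lambda,s,\epsilon;t)$ by $\sigma^k$. Replacing $t$ by $t'$ multiplies it by $\epsilon(t't^{-1})$, and for $k=0$ it is $\epsilon(t)\pi(\lambda,s,\epsilon)$. Let $\Pi(\lambda,s,t)$ be the sum of these extensions. Then $Res\,\Pi(\lambda,s,t)(x,y)$ is unchanged when the same element of $GL(2;\Z)$ is applied to $(s,t)$ and to $(x,y)$, provided the first degree stays positive. In particular
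$$Res\,\Pi(\lambda,s,t)(x,y)=Res\,\Pi(\lambda,t,s)(y,x)\qquad(m,k\geq1).$$
If $(\lambda,s,h)\in\En(1,0)$ and $s^m=1$, and if $Sh_m$ is the Shintani descent of degree $m$, then
$$Res\,\Pi(\lambda,s,h)=Sh_m\,Res\,\Pi(\lambda,h,s).$$}

The last formula is the form taken by Waldspurger's theorem for ramified parameters. Shintani descent replaces Lusztig's involution: for a reductive group with connected centre and $m$ sufficiently divisible, it is the operation which turns irreducible characters into almost characters \cite{Sho}. The triples with $s$ of finite order account for all restrictions, cf. 3.3.

One can also stay over $F$. Let $V^0\subset\C^{2n}$ be the sum of the $I$-isotypic components whose type is self-dual and fixed by Frobenius. For a tame parameter, it is the sum of the eigenspaces of inertia for the two characters of square $1$. On $V^0$ we write $s=s_*s_0$, where $s_*$ depends only on $\lambda$ and $s_0$ centralizes $\lambda$, cf. 3.2. When $s_0^2=1$, let ${\cal F}(\lambda,s,h)$ be obtained by exchanging $s_0$ and $h$ on $V^0$ and changing nothing on its orthogonal. Let ${\cal R}$ be the space of restrictions of virtual representations of $G_{iso}(F)$ and $G_{an}(F)$.

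\stm{Theorem B}{The map ${\cal F}$ descends through $Res\circ\Pi$ to an involution $\mathfrak F$ of ${\cal R}$. One has $\mathfrak F=Tw\circ\Omega\circ Tw$, where $Tw$ is Asai's twisting operator and $\Omega$ is an explicit sign which is constant on Bernstein components. In unipotent reduction and for $p>6n+4$, it is the involution of \cite{W1}.}

Theorem B comes from a short observation: twisting multiplies the transfer factor by a character of the endoscopic group (Lemma 1.4). Theorem A needs in addition the twisted endoscopic character identities for unramified base change (Proposition 2.8). We prove them in every degree, for every elliptic endoscopic datum and for both forms over $F_m$. When $m$ is even, the non-split form does not come from $F$.

The description of Shintani descent by commuting pairs is taken from Kottwitz \cite{K2} and Deshpande \cite{De}, see also \cite{DM2}. The link between Fourier matrices, twisting and Frobenius eigenvalues, which suggests the formula of Theorem B, is due for finite groups to Asai and to Digne and Michel \cite{As,DM1}. Our computation of transfer factors follows Kottwitz \cite{K4}, who treats the quasi-split twisted space. Identities of the shape of Proposition 2.8 are predicted by Kaletha \cite{Ka}, and the global method is modelled on Chapter 6 of \cite{Ar}.

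\medskip

{\bf Remark.} We use the classifications of Arthur \cite{Ar} and Ishimoto \cite{Is}, and the stable twisted trace formula \cite{MW2}. The statements which these works left as hypotheses are the subject of the preprints \cite{AGIKMS} and \cite{HD}. Two things are not done here. For general $(m,k)$ the extensions $\tilde\pi$ are characterized by a character identity, not given by a formula. And we do not compare Shintani descent with character sheaves, which is a question about the groups ${\bf K}$ alone.

\medskip

The first section sets up the objects, the second proves the character identities, and the third proves the two theorems. The notation is indexed at the end.

\section{Commuting pairs and representations}

\subsection{Commuting pairs}

Let $L$ be the completion of the maximal unramified extension of $F$, $\sigma$ its Frobenius and $\varpi$ a uniformizer of $F$. Let $G=G_n$ be the special orthogonal group of the form $x_{n+1}^2+\sum_{i\leq n}x_ix_{2n+2-i}$, with a pinning defined over $\Z$. Put ${\cal G}=G(L)\rtimes\sigma^{\Z}$. The elements of $G(L)\sigma^j$ are said to have degree $j$. The valuation of the spinor norm extends to a homomorphism $\kappa:{\cal G}\to\Z/2\Z$ with $\kappa(\sigma)=0$.

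Define $\omega\in G(F)$ on the standard basis by $v_1\mapsto\varpi v_{2n+1}$, $v_{2n+1}\mapsto\varpi^{-1}v_1$, and $v_i\mapsto-v_i$ for the other $i$. Then $\omega^2=1$, $\kappa(\omega)=1$, and $\omega$ stabilizes an alcove $\mathfrak a$ of the diagonal apartment. For $m\geq1$ and $e\in\{0,1\}$, let $G_{m,e}$ be the centralizer of $\omega^e\sigma^m$ in $G(L)$. It is the group of $F_m$-points of the split form of $G$ over $F_m$ if $e=0$, and of the non-split form if $e=1$. The elements of degree $k$ which commute with $\omega^e\sigma^m$ form the twisted space $G_{m,e}\sigma^k$.

For $m\geq1$ and $k\in\Z$, let $X(m,k)$ be the set of commuting pairs $(x,y)$ in ${\cal G}$, of degrees $(m,k)$, such that $x$ is $G(L)$-conjugate to $\sigma^m$ or $\omega\sigma^m$. A matrix $\beta=(\beta_{ij})\in GL(2;\Z)$ acts on the commuting pairs of any group by
$$\beta(x,y)=(x^{\beta_{11}}y^{\beta_{12}},\,x^{\beta_{21}}y^{\beta_{22}}).$$
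It acts linearly on degrees. With $d=\gcd(m,k)$, the norm of a pair of degrees $(m,k)$ is $y^{m/d}x^{-k/d}\in G(L)$. It is preserved by $\beta$ up to inversion. A pair is called regular if its norm is strongly regular semisimple.

An extension of a representation $\pi$ of $G_{m,e}$ is a map $\tilde\pi$ from $G_{m,e}\sigma^k$ to the automorphisms of its space such that $\tilde\pi(gyg')=\pi(g)\tilde\pi(y)\pi(g')$. For $\pi$ of finite length, its character is a locally integrable function, locally constant on the regular set \cite{Cl1}. We incorporate the Kottwitz sign and put
$$\Theta_{\tilde\pi}(\omega^e\sigma^m,y)=(-1)^e\,trace\,\tilde\pi(y).$$
We extend $\Theta_{\tilde\pi}$ by conjugation, and by $0$ where $\kappa(x)\neq e$, to the regular set of $X(m,k)$. Virtual representations are identified with the corresponding linear combinations of such functions.

\subsection{The restriction map and the Shintani operators}

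Let $\K$ be the stabilizer in $G(L)$ of a point in the closure of $\mathfrak a$. It is a parahoric subgroup, or the semi-direct product of one with $\{1,\omega\}$. For $i\geq0$, let $\K_i$ be its Moy--Prasad subgroup of level $i+$, and put ${\bf K}_i=\K/\K_i$. Write $X_{\K}(m,k)$ for the set of commuting pairs in $\K\sigma^m\times\K\sigma^k$, and define $X_{{\bf K}_i}(m,k)$ in the same way.

By Lang's theorem, an element of $\K\sigma^m$ is $\K$-conjugate to exactly one element $x=\omega^e\sigma^m$, where $e=1$ occurs only if $\omega\in\K$. Moreover ${\bf K}_i^x=\K^x/\K_i^x$. Thus $X_\K(m,k)\subset X(m,k)$, and an invariant function on $X_{{\bf K}_i}(m,k)$ is a family of class functions on the finite cosets ${\bf K}_i^x\sigma^k$. Every maximal compact subgroup of $G_{m,e}$ is conjugate to one of the groups $\K^x$.

Let ${\cal C}(m,k)$ be the product, over all $\K$ and $i$, of these spaces of invariant functions. For an extension $\tilde\pi$, define $Res\,\tilde\pi\in{\cal C}(m,k)$ as follows. Its value at $(x,y)$, with $x=\omega^e\sigma^m$, is $(-1)^e$ times the trace of $\tilde\pi(y)$ on the vectors fixed by $\K_i^x$. It is zero for the other value of $e$.

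Whenever $\beta(m,k)=(m',k')$ with $m,m'\geq1$, we obtain an isomorphism
$$Sh_\beta:{\cal C}(m',k')\to{\cal C}(m,k),\qquad f\mapsto f\circ\beta.$$
For $\beta(x,y)=(x^my,x)$ this is the Shintani descent $Sh_m:{\cal C}(m,1)\to{\cal C}(1,0)$. Indeed, if $y=g\sigma^m(g)^{-1}$, then $\beta(\sigma,y)$ is conjugate to $(\sigma^m,g^{-1}\sigma(g)\sigma)$. For $\beta(x,y)=(xy,y)$ it is the twisting operator $Tw$ of ${\cal C}(1,0)$.

\stm{Lemma}{Let $\Pi$ and $\Pi'$ be virtual representations for $(m,k)$ and $(m',k')$. If $\Theta_\Pi=\Theta_{\Pi'}\circ\beta$ on the regular set of every $X_\K(m,k)$, then $Res\,\Pi=Sh_\beta Res\,\Pi'$.}

Proof. The set $Y$ of $\K$-orbits in $X_\K(m,k)$ is the disjoint union of the sets of $\K^x$-orbits in $\K^x\sigma^k$. It is therefore the projective limit of the finite sets $Y_i$ of orbits in $X_{{\bf K}_i}(m,k)$. Give $Y$ the image of the invariant probability measures on the cosets $\K^x\sigma^k$. The induced mass of a point of $Y_i$ is the inverse of the order of the centralizer of the pair. Since $\beta$ preserves centralizers, it preserves these measures. The value of $Res\,\Pi$ at a point of $Y_i$ is the mean of $\Theta_\Pi$ on its fibre in $Y$, and the non-regular set is negligible. $\square$

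\subsection{Parameters}

Fix a lift $\Phi\in W_F$ of $\sigma$. Put $V=\C^{2n}$ and $\hat G=Sp(V)$. Let $\lambda:I\times SL(2;\C)\to\hat G$ be a homomorphism which is smooth on $I$ and algebraic on $SL(2;\C)$. Put
$$Z_j(\lambda)=\{g\in\hat G;\ g\lambda(w)g^{-1}=\lambda(\Phi^jw\Phi^{-j})\text{ for all }w\}.$$
An element of $\hat G$ is called compact if it lies in a compact subgroup. A compact $s\in Z_m(\lambda)$ defines a tempered parameter $\phi$ over $F_m$, which extends $\lambda$ by $\phi(\Phi^m)=s$. Let $Z(\lambda,s)$ be its centralizer and ${\bf Z}(\lambda,s)$ the group of components. Taking determinants on multiplicity spaces identifies ${\bf Z}(\lambda,s)$ with a product of groups $\{\pm1\}$, one for each irreducible symplectic constituent of $\phi$.

By \cite{Ar} Theorems 1.5.1 and 2.2.1, and by \cite{Is} for the non-split form, the irreducible tempered representations of $G_{m,0}$ and $G_{m,1}$ are the $\pi(\phi,\epsilon)=\pi(\lambda,s,\epsilon)$, where $\epsilon$ is a character of ${\bf Z}(\lambda,s)$. The form is given by $(-1)^e=\epsilon(-1)$. Write $\Theta^{st}_\phi$ for the stable character of the packet of the split form. Write $\pi^{GL}(\phi_1)$ for the representation of a general linear group with parameter $\phi_1$, and $\eta_K$ for the unramified quadratic character of a $p$-adic field $K$. We use three standard properties.

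(1) Let $\phi=\phi_1\oplus\phi_0\oplus\phi_1^\vee$. The induced representation $\pi^{GL}(\phi_1)\rtimes\pi(\phi_0,\epsilon_0)$ is the sum of the $\pi(\phi,\epsilon)$ with $\epsilon$ extending $\epsilon_0$. If $\phi_1$ has no symplectic irreducible constituent, the two groups of components coincide.

(2) The classification commutes with the action of $Gal(F_m/F)$. This holds because it is characterized by endoscopic identities.

(3) $\Theta^{st}_{\phi\otimes\eta_{F_m}}=(-1)^\kappa\Theta^{st}_\phi$. This follows from the twisted transfer to $GL(2n)$, under which the determinant corresponds to the spinor norm.

Let $\En(m,k)$ be the set of triples $(\lambda,s,t)$, where $s\in Z_m(\lambda)$ and $t\in Z_k(\lambda)$ are compact and commute, and where $h=t^{m/d}s^{-k/d}$ satisfies $h^2=1$. The formula $\beta(\lambda,s,t)=(\lambda,\beta(s,t))$ gives a bijection of $\En(m,k)$ onto $\En(m',k')$.

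The element $t$ acts on ${\bf Z}(\lambda,s)$ by the permutation of the constituents of $\phi$ induced by $\sigma^k$. We call $\epsilon$ invariant if it is fixed by this action. By (2), this holds exactly when $\pi(\lambda,s,\epsilon)$ has an extension to $G_{m,e}\sigma^k$.

\subsection{Endoscopy; the function $\Xi$}

Let $(\lambda,r,h)\in\En(1,0)$, and put
$$\Pi(\lambda,r,h)=\sum_\epsilon\epsilon(h)\pi(\lambda,r,\epsilon).$$
The parameter $(\lambda,r)$ splits as $\psi_+\oplus\psi_-$ along the eigenspaces of $h$, of dimensions $2n_+$ and $2n_-$. Put $H=G_{n_+}\times G_{n_-}$ and $\Theta^{st}_\psi=\Theta^{st}_{\psi_+}\otimes\Theta^{st}_{\psi_-}$. Let $\Delta_h$ be the transfer factor of \cite{LS} for $(H,G)$, normalized by the pinning and without its term $\Delta_{IV}$. Let $D^G$ and $D^H$ be the absolute values of the Weyl discriminants.

Let $T$ be a torus over $F$ and let $h\in\hat T$ be Galois invariant with $h^2=1$. Composing the Kottwitz homomorphism $T(L)\to X_*(T)_I$ with $h$ gives a character of $T(L)$. We extend it to $T(L)\rtimes\sigma^\Z$, trivially on $\sigma$, and denote it by $\langle\cdot,h\rangle$.

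Consider any regular commuting pair $(u,\gamma)$ in ${\cal G}$ of degrees $(1,0)$. We do not assume that it lies in $X(1,0)$. The geometric class of $\gamma$ is defined over $F$. Being strongly regular, it meets $G(F)$, cf. \cite{K1}. Since tori over $L$ have trivial $H^1$, we may conjugate the pair so that $\gamma\in G(F)$. Then $u\in T(L)\sigma$, where $T$ is the centralizer of $\gamma$. Put
$$(1)\qquad\Xi_{\lambda,r,h}(u,\gamma)=\sum_{\gamma_H}\frac{D^H(\gamma_H)^{1/2}}{D^G(\gamma)^{1/2}}\,\Delta_h(\gamma_H,\gamma)\,\langle u,h\rangle\,\Theta^{st}_\psi(\gamma_H).$$
The sum is over the stable classes of $H(F)$ which match $\gamma$. In each term, $h$ is viewed in $\hat T$ through the admissible isomorphism sending $\gamma_H$ to $\gamma$. Another choice $g\gamma g^{-1}\in G(F)$ multiplies both $\Delta_h$ and $\langle u,h\rangle$ by the sign $\langle g^{-1}\sigma(g),h\rangle$. So (1) is well defined and invariant under conjugation. The endoscopic identities of \cite{Ar} and \cite{Is} read

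(2) $\Xi_{\lambda,r,h}=\Theta_{\Pi(\lambda,r,h)}$ on the regular set of $X(1,0)$.

\stm{Lemma}{If $\beta(1,0)=(1,0)$, then $\Xi_{\beta(\lambda,r,h)}\circ\beta=\Xi_{\lambda,r,h}$.}

Proof. The stabilizer of $(1,0)$ is generated by $(u,\gamma)\mapsto(u\gamma,\gamma)$ and $(u,\gamma)\mapsto(u,\gamma^{-1})$.

Replacing $u$ by $u\gamma$ multiplies the term of (1) indexed by $\gamma_H=(\gamma_+,\gamma_-)$ by $\langle\gamma,h\rangle$. The element $h$ is the central element $(1,-1)$ of $\hat H$. By functoriality of the Kottwitz homomorphism, $\langle\gamma,h\rangle=(-1)^{\kappa(\gamma_-)}$. On the other hand, replacing $r$ by $rh$ replaces $\psi_-$ by $\psi_-\otimes\eta_F$. By 1.3(3), this multiplies the term by the same sign.

For the second generator, recall that an isometry of a quadratic space is conjugate to its inverse in the orthogonal group. The dimension being odd, there is $w\in G(F)$ with $w\gamma w^{-1}=\gamma^{-1}$. Since $\gamma$ is strongly regular and the Weyl group contains $-1$, the element $w$ acts on $T$ by inversion. So $(c\sigma,\gamma^{-1})$ is conjugate to $(c^{-1}\sigma,\gamma)$ for $c\in T(L)$. We conclude because $\langle c^{-1},h\rangle=\langle c,h\rangle$ and $h^{-1}=h$. $\square$

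\medskip

Now let $(\lambda,s,t)\in\En(m,k)$. Choose $\beta$ with $\beta(m,k)=(d,0)$, apply (1) over $F_d$, and put
$$(3)\qquad\Xi_{\lambda,s,t}=\Xi_{\beta(\lambda,s,t)}\circ\beta.$$
This is a function on the regular commuting pairs of degrees $(m,k)$. By the lemma, it does not depend on $\beta$. Consequently (3) holds for every $\beta$ such that the first coordinate of $\beta(m,k)$ is positive.

\section{Twisted endoscopy for unramified base change}

The aim of this section is to decompose $\Xi_{\lambda,s,t}$ into twisted characters on $X(m,k)$. From 2.1 to 2.7 we assume $m\geq2$ and $\gcd(m,k)=1$.

\subsection{Endoscopic data and transfer}

Let $K$ be a local field of characteristic $0$ or a number field, and let $\nu:W_K\to\Z/2m\Z$ be a continuous homomorphism. Let $\theta$ be the automorphism $(\theta g)_i=g_{i+1}$ of $G^{\Z/m\Z}$. Let $R$ be the form of this group with Galois action $(w\cdot g)_i=w(g_{i-\nu(w)})$. Thus $R=Res_{E/K}G$, where $E$ is the cyclic \'etale algebra of degree $m$ defined by $\nu$. For $z\in Z^1(K,R)$, let $\tilde R_z$ be the twist of $R\theta$ by $z$.

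The group $W_K$ acts on $\hat R=\hat G^m$ by $w\mapsto\hat\theta^{\nu(w)}$. For $h\in\hat G$ with $h^2=1$, put
$${\bf h}=(h,1,\dots,1)\hat\theta,\qquad\zeta(w)={\bf h}^{\nu(w)}\hat\theta^{-\nu(w)}\in\{1,h\}^m.$$
We have ${\bf h}^m=diag(h)$. The centralizer of ${\bf h}$ in ${}^LR$ is the image of the embedding
$${}^LH\to{}^LR,\qquad(g,w)\mapsto diag(g)\zeta(w)\rtimes w.$$
This defines an elliptic endoscopic datum for $\tilde R_z$. By Shapiro's lemma, it carries a parameter $(\psi_+,\psi_-)$ of $H$ to the parameter
$$(1)\qquad\psi_+|_E\oplus(\eta\otimes\psi_-|_E)$$
of $G$ over $E$, where $\eta=(-1)^{\nu/m}$.

Suppose that $K$ is local. Let $\tilde\delta\in\tilde R_z(K)$ be strongly regular, with norm $\gamma\in G(K)$. Let $T$ be the centralizer of $\gamma$, and put $U=Res_{E/K}T$. Conjugating $(z,\tilde\delta)$ into $U\theta$ gives a class $inv(\gamma,\tilde\delta)\in H^1(K,U\stackrel{1-\theta}{\longrightarrow}U)$. The pair $(\zeta,(h,1,\dots,1))$ defines a class $A_h\in H^1(W_K,\hat U\stackrel{1-\hat\theta}{\longrightarrow}\hat U)$. These two groups are paired in \cite{KS} A.3.

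Let $\tilde\Delta_h$ be the transfer factor of \cite{KS} 5.3 and \cite{KS2}, normalized by the pinning and by $z$ as in \cite{Ka} Section 4. We omit $\Delta_{IV}$ and any Kottwitz sign. Then
$$(2)\qquad\tilde\Delta_h(\gamma_H,\tilde\delta)=\Delta_h(\gamma_H,\gamma)\,\langle inv(\gamma,\tilde\delta),A_h\rangle.$$
Indeed, $R^\theta=G$, the restricted roots are the roots of $T$ in $G$, and the norm identifies the coinvariants $U_\theta$ with $T$. So the terms $\Delta_I$ and $\Delta_{II}$ of the two factors agree. The remaining term of $\tilde\Delta_h$ pairs $inv(\gamma,\tilde\delta)$ with a hypercocycle. This hypercocycle is formed from $(h,1,\dots,1)$ and from the cocycle comparing two embeddings of ${}^LT$ in ${}^LR$, one through ${}^LH$ and one through the diagonal ${}^LG$. That cocycle is $diag(a_T)\zeta$, where $a_T$ is the cocycle defining $\Delta_{III_2}(\gamma_H,\gamma)$. The diagonal map is dual to the norm, which sends $inv(\gamma,\tilde\delta)$ to $\gamma$. So $a_T$ contributes $\Delta_{III_2}(\gamma_H,\gamma)$, and what remains is $A_h$. Since $A_h^2=1$, the sign conventions for the pairing play no role. This proves (2).

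In the matching of orbital integrals, we identify the centralizers of $\tilde\delta$ and of $\gamma_H$ with $T(K)$ and give them the same measure. We normalize the integrals by $D^G(\gamma)^{1/2}$ and $D^H(\gamma_H)^{1/2}$. The other conventions in use differ from this one by powers of $|m|_K$, which cancel globally. By the Weyl integration formula, the transfer of $\Theta^{st}_\psi$ is the function
$$(3)\qquad\tilde\delta\mapsto\sum_{\gamma_H}\frac{D^H(\gamma_H)^{1/2}}{D^G(\gamma)^{1/2}}\,\tilde\Delta_h(\gamma_H,\tilde\delta)\,\Theta^{st}_\psi(\gamma_H).$$
We need three facts, for $\psi$ tempered.

(4) If $K$ is $p$-adic, (3) is a finite linear combination of characters of extensions of irreducible tempered representations (\cite{MW2} Chapter XI).

(5) Suppose $\nu=0$ and $z=1$. Then (3) is the sum, over the members $\pi$ of the packet of $G(K)$, of $\epsilon_\pi(h)$ times the twisted character of $\pi^{\otimes m}$, on which $\theta$ acts by permutation. Here $\epsilon_\pi$ is the character attached to $\pi$. In fact $\tilde\delta$ is conjugate to an element $(\gamma,1,\dots,1)\theta$, for which the pairing in (2) is trivial, and we are reduced to ordinary endoscopy.

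(6) Suppose that $K$ is $p$-adic, $\nu$ is unramified and $z=1$. Then the units of the spherical Hecke algebras match. This is the twisted fundamental lemma, valid in every residual characteristic by \cite{LMW,LW}. Our normalization is the right one. To see this, take $\tilde\delta$ to be an integral point of the diagonal twisted torus: the factor (2) and the two normalized orbital integrals are then equal to $1$.

\subsection{Computation of the transfer factor}

Take $K=F$ and $\nu$ unramified, with $\nu(\Phi)$ odd and $k\nu(\Phi)\equiv1$ mod $m$. Then $E=F_m$, $\eta=\eta_E$, and $\theta$ acts on $R(F)=G(E)$ by $\sigma^k$.

We may take $z$ unramified. A pair $(z,\tilde\delta)$ is then a commuting pair $(z_\sigma\sigma,\tilde\delta)$ in $R(L)\rtimes\Z^2$, where $\Z^2=\langle\sigma,\theta\rangle$. The stabilizer $\Lambda\subset\Z^2$ of the factor of index $0$ has the basis $\sigma^m,\sigma^k\theta$. Let $x$ and $y$ be the components of index $0$ of $(z_\sigma\sigma)^m$ and $(z_\sigma\sigma)^k\tilde\delta$, viewed in ${\cal G}$. By Shapiro's lemma, $(z,\tilde\delta)\mapsto(x,y)$ identifies the two spaces $\tilde R_z(F)$ with the two spaces $G_{m,e}\sigma^k$. The norm of $\tilde\delta$ becomes $y^mx^{-k}$. If we conjugate $(x,y)$ so that this norm is $\gamma\in G(F)$, then $x$ and $y$ lie in $T(L)\rtimes\sigma^\Z$. They represent the image of $inv(\gamma,\tilde\delta)$ in
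$$H^1(\sigma^\Z,U(L)\to U(L))=H^1(\Z^2,U(L))=H^1(\Lambda,T(L)).$$

\stm{Lemma}{There are integers $a,b$, independent of $n$, $T$ and $h$, with $a$ odd and $ak-bm=1$, such that $\langle inv(\gamma,\tilde\delta),A_h\rangle=\langle y^ax^{-b},h\rangle$.}

Proof. The statement makes sense for any torus $T$ over $F$, any Galois invariant $h\in\hat T$ with $h^2=1$, and any class in $H^1(F,U\to U)$. We prove it in that generality.

By \cite{K3} Sections 11 and 12, the pairing extends to $H^1(\sigma^\Z,U(L)\to U(L))$. Moreover, the pairing with a class inflated from $H^1(\sigma^\Z,\hat U^I\to\hat U^I)$ is computed, up to inversion, as follows: one passes to $H^1(\sigma^\Z,X_*(U)_I\to X_*(U)_I)$ by the Kottwitz homomorphism, and uses the duality between $X_*(U)_I$ and $\hat U^I$.

The class $A_h$ is so inflated. It is the image, under $-1\mapsto h$, of a class with coefficients in $\{\pm1\}^m$ which depends on neither $T$ nor $h$. So the pairing is the value of one fixed character of
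$$H^1(\Z^2,\{\pm1\}^m)=Hom(\Lambda,\{\pm1\})$$
on the homomorphism which takes the values $\langle x,h\rangle$ and $\langle y,h\rangle$ on the basis. It is therefore equal to $\langle x,h\rangle^i\langle y,h\rangle^j$, for fixed $i,j\in\Z/2\Z$.

We test this on two tori, with $h=-1$. First take $T={\mathbb G}_m$ and $(x,y)=(\sigma^m,\varpi\sigma^k)$. This class comes from $\varpi\in U(F)$, and the pairing is the Langlands pairing $\eta_E(\varpi)=-1$. Hence $j=1$.

Next let $T$ be the norm one torus of a quadratic extension, let $c$ represent the non-trivial class of $H^1(F,T)$, and take $(x,y)=((c\sigma)^m,(c\sigma)^k)$. This class comes from the diagonal morphism of complexes $(T\to1)\to(U\to U)$, whose dual sends $A_h$ to $h$. The pairing is the Tate--Nakayama pairing $\langle c,h\rangle=-1$. Hence $im+jk$ is odd.

This last congruence has two solutions modulo $2$, which differ by $(k,m)$. Both lift to integral solutions $(-b,a)$ of $ak-bm=1$. $\square$

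\medskip

Fix $a$ and $b$. To $(\lambda,s,t)\in\En(m,k)$ attach $(\lambda,r,h)\in\En(1,0)$ by
$$(1)\qquad r=t^as^{-b},\quad h=t^ms^{-k};\qquad\text{conversely}\quad s=r^mh,\quad t=r^kh^b.$$
Comparing 2.1(2) and 2.1(3) with 1.4(1) and 1.4(3), we obtain:

(2) on $X(m,k)$, the function $\Xi_{\lambda,s,t}$ is the twisted transfer of the stable character $\Theta^{st}_\psi$ attached to $(\lambda,r,h)$.

For the rest of Section 2, the functions $\Xi$ are restricted to $X(m,k)$.

\subsection{Induction}

\stm{Lemma}{Suppose that $\lambda$, $s$ and $t$ preserve a decomposition $V=V_1\oplus V_0\oplus V_1^*$, with $V_1$, $V_1^*$ isotropic and $V_0$ orthogonal to both. Let $\phi_1$ be the parameter defined by $(\lambda,s)$ on $V_1$, and let $\Xi_0$ be the function attached to the triple on $V_0$. Then $\Xi_{\lambda,s,t}$ is parabolically induced from $\tilde\pi^{GL}(\phi_1)\otimes\Xi_0$, where $\tilde\pi^{GL}(\phi_1)$ is the extension for which $\sigma^k$ fixes the Whittaker functional.}

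If $V_0=0$, this includes the vanishing of $\Xi_{\lambda,s,t}$ for $e=1$. Note that the result does not depend on the action of $t$ on $V_1$.

\medskip

Proof. Split $V_1=V_1^+\oplus V_1^-$ under $h$. The character $\Theta^{st}_\psi$ is induced from a Levi subgroup of $H$ with two linear factors, of ranks $\dim V_1^\pm$. Transfer commutes with induction, the transfer factor for a Levi space being the restriction of the given one (\cite{MW2} I.3). The restriction of $\Delta_h$ is the factor of the same kind for $V_0$.

On a linear factor we may take $(x,y)=(\sigma^m,\delta\sigma^k)$. Since $a$ is odd, its contribution to $\langle y^ax^{-b},h\rangle$ is $1$ for $V_1^+$ and $\eta_E(\det\delta)$ for $V_1^-$. Now apply Shintani's identity for tempered representations of linear groups (\cite{AC} Chapter I, Theorem 6.2). Base change is restriction of parameters (\cite{HT} Lemma VII.2.6). So the transfers to the two linear factors are the Whittaker-normalized extensions of the representations with parameters $\phi_1|_{V_1^\pm}$. This normalization is preserved by induction (\cite{AC} Chapter I, Section 2), and the lemma follows by induction in stages. $\square$

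\subsection{Blocks}

A block is a triple $(g,\mu,e)$, where $g$ divides $m$, $\mu$ is an irreducible symplectic representation of $W_{F_g}\times SL(2;\C)$ on a space $V'$, and $e\in\Z/2\Z$. It defines a triple $(\lambda,r,h)$: the parameter $(\lambda,r)$ is induced from $\mu$, on the orthogonal sum $\oplus_{i=0}^{g-1}r^iV'$, and $h=(-1)^e$. Let $\alpha$ act by $-1$ on $V'$ and by $1$ on the other summands.

Put $m'=m/g$. The flipped block is $(g,\mu\otimes\eta_{F_g},e+m')$. Since $(r\alpha)^g=-r^g$, it is realized on the same space by $(\lambda,r\alpha,(-1)^{m'}h)$. The element $s=r^mh$ is the same for both, and $\alpha\in Z(\lambda,s)$.

Now take a non-empty finite family of blocks $(g_j,\mu_j,e_j)_{j\in J}$, and let $V$ be the orthogonal sum of their spaces $V_j$. For $\dd=(d_j)\in(\Z/2\Z)^J$, flip the blocks with $d_j=1$. By 2.2(1) we get triples $(\lambda,s,t_\dd)$, all with the same parameter $\phi=(\lambda,s)$. Put $\Xi_\dd=\Xi_{\lambda,s,t_\dd}$ and $\alpha^\dd=\prod_j\alpha_j^{d_j}$. Then

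(1) $\epsilon(t_\dd t_0^{-1})=\epsilon(\alpha^\dd)$ for every invariant $\epsilon$.

Indeed, such an $\epsilon$ is fixed by $r$. On a flipped block, $t_\dd t_0^{-1}=(r\alpha)^kr^{-k}(-1)^{m'b}$. The element $(r\alpha)^kr^{-k}$ is a product of $|k|$ conjugates of $\alpha$ under powers of $r$, and $-1$ is a product of $g$ of them. Finally $k+gm'b\equiv ak-bm=1$ mod $2$.

Fix a unitary extension $\tilde\pi$ of each irreducible tempered $\pi$ which has one. By 2.1(4) and 2.2(2), we can write
$$(2)\qquad\Xi_\dd=\sum_\pi C(\dd,\pi)\,\Theta_{\tilde\pi}.$$

\subsection{Globalization}

\stm{Lemma}{For every $l\geq1$, there are totally real fields $\dot F\subset\dot E'$, with $\dot E'/\dot F$ cyclic of degree $2m$ and everywhere unramified, an isomorphism $\dot\nu:Gal(\dot E'/\dot F)\to\Z/2m\Z$, and a set $\Sigma$ of $l$ places at each of which $(\dot F,\dot\nu)$ localizes to $(F,\nu)$.}

Proof. We use weak approximation and Krasner's lemma. Choose a totally real field having $F$ as a completion. Over it, choose a polynomial which defines $F_{2m}$ at that place and has only real roots at the infinite places. Its splitting field $M$ is totally real and has a place $w$ with $M_w=F_{2m}$. Let $F'$ be the decomposition field of $w$, so that $Gal(M/F')=Gal(F_{2m}/F)$.

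Choose a totally real extension $\dot F/F'$ of degree $2ml$ in which the place below $w$ splits completely, and such that $\dot F\otimes F'_v\simeq(M\otimes F'_v)^l$ for every $v$ ramified in $M$. Put $\dot E'=M\dot F$. The places above such a $v$ split completely in $\dot E'$. The places above $w$ are inert and have the same Frobenius. Since $\nu(\Phi)$ generates $\Z/2m\Z$, the lemma follows. $\square$

\medskip

Let $\dot E$ and $\dot F_j$ be the subextensions of degrees $m$ and $g_j$, and let $\dot\eta$ be the quadratic character of $\dot E'/\dot E$. Fix a finite place $v_1$ which splits completely in $\dot E'$. For each $v\in\Sigma$, let a subset $J_v\subset J$ be given. Put $N_j=\dim\mu_j$. We claim:

(1) there are cuspidal representations $\dot\mu_j$ of $GL(N_j)$ over $\dot F_j$, of symplectic type and everywhere tempered, with the following properties. At $v\in\Sigma$ with $j\in J_v$, the parameter is $\mu_j$. At the places above $v_1$, the parameters are irreducible, and they are pairwise distinct as $j$ and the place vary. At all other finite places, $\dot\mu_j$ is unramified.

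There are infinitely many irreducible symplectic parameters of each even dimension, so we can prescribe the parameters above $v_1$. By \cite{Shi} Theorems 4.11 and 5.8, the split group $SO(N_j+1)$ over $\dot F_j$ has a cuspidal representation which is a prescribed discrete series at finitely many finite places, is unramified at the other finite places, and is a discrete series with arbitrarily regular infinitesimal character at infinity. Regularity forces its Arthur parameter to be generic. The constituents of that parameter are self-dual and regular algebraic, hence everywhere tempered (\cite{Ca} and \cite{Cl2} Lemme 4.9). The localizations of the parameter are therefore the parameters of the local components. They are irreducible above $v_1$, so there is a single constituent $\dot\mu_j$. This proves (1).

Write $BC$ for base change to $\dot E$ and $AI$ for automorphic induction to $\dot F$, cf. \cite{AC,He}. Put $\dot\phi_j=\dot\eta^{e_j}BC(\dot\mu_j)$. The components above $v_1$ show that $\dot\phi_j$ is cuspidal and has exactly $g_j$ Galois conjugates, and that all these conjugates are distinct as $j$ varies. They are of symplectic type, because their components above $v_1$ are not orthogonal (\cite{Ar} Theorem 1.4.2). Their sum $\dot\phi$ is thus a generic discrete parameter of $G$ over $\dot E$. For the same reasons $AI(\dot\mu_j)$ is cuspidal of symplectic type.

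Let $\chi$ be a faithful character of $Gal(\dot E'/\dot F)$. It restricts to $\dot\eta$ over $\dot E$, and $\chi^{m'_j}$ restricts to a quadratic character over $\dot F_j$. For $\dd\in(\Z/2\Z)^J$, define $\dot\psi_\dd=(\dot\psi_+,\dot\psi_-)$ by placing $AI(\dot\mu_j)\chi^{m'_jd_j}$ in the component of sign $(-1)^{e_j+m'_jd_j}$. This is a generic discrete parameter of one of the groups $H$ over $\dot F$. We claim:

(2) the $\dot\psi_\dd$ are distinct, and they are the only global parameters of the groups $H$ whose Hecke eigenvalues are carried by 2.1(1) to those of $\dot\phi$.

Let $(\dot\psi_+,\dot\psi_-)$ be such a parameter. By the theorem of Jacquet and Shalika, $BC(\dot\psi_+)\boxplus\dot\eta BC(\dot\psi_-)=\dot\phi$. So the parameter is generic, and each of its cuspidal constituents accounts for the Galois orbit of one $\dot\phi_j$. Each orbit is self-dual and occurs once, so each constituent is self-dual.

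By the description of the fibres of base change, the constituent attached to $j$ is $AI(\dot\mu_j)\chi^i$ for some $i$, in the component of sign $(-1)^{e_j+i}$. We have $AI(\dot\mu_j)\chi^i\simeq AI(\dot\mu_j)$ if and only if $\dot\mu_j\chi^i$ is a Galois conjugate of $\dot\mu_j$. The components above $v_1$ force this conjugate to be $\dot\mu_j$ itself. The base change of $\dot\mu_j$ to $\dot E'$ is cuspidal, so the condition is that $\chi^i$ be trivial over $\dot F_j$, that is, $2m'_j\mid i$. Self-duality then means $m'_j\mid i$. This leaves the two distinct possibilities $i=0$ and $i=m'_j$, and proves (2).

For $v\in\Sigma$, let $\phi_v$ be the localization of $\dot\phi$. Let $\alpha_{j,v}$ act by $-1$ on the localization of $\dot\phi_j$ and by $1$ on the other summands. Let $C_v(\dd,\pi)$ be the coefficient of $\Theta_{\tilde\pi}$ in the transfer of the stable character of $\dot\psi_{\dd,v}$. If $J_v=J$, these objects are the $\phi$, $\alpha_j$ and $C(\dd,\pi)$ of 2.4.

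\subsection{Comparison of trace formulas}

\stm{Proposition}{For each $v\in\Sigma$, let $\pi_v$ be an irreducible tempered representation of $G_{m,e_v}$ which has an extension. Assume that $\sum_ve_v$ is even. Then the number
$$\Big|\,2^{-|J|}\sum_\dd\prod_{v\in\Sigma}C_v(\dd,\pi_v)\Big|$$
is $1$ if $\pi_v=\pi(\phi_v,\epsilon_v)$ for all $v$, with $\prod_v\epsilon_v(\alpha_{j,v})=1$ for all $j$. Otherwise it is $0$.}

Proof. We first construct the twisted space. Let $T_1$ be the norm one torus of a quadratic extension of $\dot F$ ramified at $\Sigma$, and put $T_0=T_1\times{\mathbb G}_m^{n-1}\subset G$. By class field theory there is a unique class $z\in H^1(\dot E,T_0)$ which is non-trivial exactly at the places $v\in\Sigma$ with $e_v=1$. By uniqueness it is fixed by $\theta$. So the twist by $z$ of $(Res_{\dot E/\dot F}T_0)\theta$ has rational points, and they are Zariski dense in it. The space $\tilde R_z$ localizes to $G_{m,e_v}\sigma^k$ at $v\in\Sigma$, and to $R\theta$ elsewhere.

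The torus $T_0$ transfers to every $H$. Hence for every $h$ there is a rational strongly regular matching pair $(\gamma_H,\tilde\delta)$. On such a pair the product of the local factors 2.1(2) is $1$. This follows from the product formula of \cite{LS}, and from the fact that two global hypercohomology classes pair trivially (\cite{KS} Appendix C). So the product of our local factors is the canonical adelic factor of \cite{KS} 7.3.

We next list the elliptic endoscopic data. Since $\ker^1(\dot E,\{\pm1\})=1$, a datum is equivalent to one whose element of $\hat R\hat\theta$ commutes with its subgroup of ${}^LR$. This element is conjugate to some $(h,1,\dots,1)\hat\theta$. The centralizer of $h$ in $\hat G$ is connected, so the subgroup is the full centralizer of the element. The endoscopic group is then split, and it is elliptic exactly when $h^2=1$.

An equivalence between two of these data conjugates ${\bf h}$ to the product of ${\bf h}'$ with an element of $Z(\hat R)$. That element centralizes the subgroup attached to $h'$. It is therefore Galois invariant, and equal to $\pm1$. Now $-{\bf h}$ is conjugate to the element attached to $(-1)^mh$. So the classes of data are the orbits of the group of order $2$ which acts on the conjugacy classes of $h$ by $h\mapsto(-1)^mh$, and the group $\pi_0(Aut)$ of a datum is the stabilizer.

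The coefficient of a datum in the stabilization (\cite{MW2} VI.5.1) reduces here to $\tau(R)\tau(H)^{-1}|\pi_0(Aut)|^{-1}$. The Tamagawa numbers are $\tau(R)=2$ and $\tau(H)=|Z(\hat H)|$. Thus the stable twisted trace formula (\cite{MW2} X.8.1) reads
$$I^{\tilde R_z}_{disc}(f)=\sum_{n_++n_-=n}|Z(\hat H)|^{-1}S^H_{disc}(f^H).$$
It holds separately for each infinitesimal character and each system of Hecke eigenvalues. We keep the terms which belong to $\dot\phi$.

On the right we use 2.5(2) and the stable multiplicity formula (\cite{Ar} Corollary 3.4.3 and Theorem 4.1.2). The stable character of $\dot\psi_\dd$ occurs in $S^H_{disc}$ with coefficient $2^{-|J|}|Z(\hat H)|$. So the right side is
$$(1)\qquad2^{-|J|}\sum_\dd\prod_v\Theta^{st}_{\dot\psi_{\dd,v}}(f_v^H).$$

On the left, the discrete spectrum of a proper Levi subgroup does not contribute. Otherwise $\dot\phi$ would contain a sum $\rho\boxplus\rho^\vee$, whereas its constituents are self-dual and distinct. The multiplicity formula for generic parameters (\cite{Ar} Theorem 1.5.2, and \cite{Is}) says that a member of the global packet occurs once if the product of its local characters is trivial on the global group of components, and does not occur otherwise. So the left side is the sum, over the members which occur and are fixed by $\theta$, of the trace of $f$ in a unitary extension.

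Take for $f_v$ the spherical unit at the finite places outside $\Sigma\cup\{v_1\}$. By 2.1(6), these places contribute $1$ to (1). On the left they select the spherical member of the packet, whose character is trivial. At the remaining places, use linear independence of twisted characters. At $v_1$ and at the infinite places, pick $\pi^{\otimes m}$, where $\pi$ is the member of the packet with trivial character. By 2.1(5), its coefficient is $1$ for every $\dd$. At $v\in\Sigma$, pick $\pi_v$. Up to sign, the coefficient in (1) of the twisted character so chosen is $2^{-|J|}\sum_\dd\prod_vC_v(\dd,\pi_v)$.

On the left the coefficient has absolute value $1$ or $0$, according to whether the representation occurs or not. The global group of components is generated by the elements attached to the $\dot\phi_j$ and to their conjugates. The $\epsilon_v$ are invariant, so the condition for occurrence is the one stated. $\square$

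\subsection{The case of a sum of blocks}

\stm{Lemma}{In the situation of 2.4, there are unitary extensions $\tilde\pi_\epsilon$ of the $\pi(\phi,\epsilon)$, for $\epsilon$ invariant, such that $\Xi_\dd=\sum_\epsilon\epsilon(\alpha^\dd)\Theta_{\tilde\pi_\epsilon}$ for all $\dd$.}

Proof. We first show that

(1) $|C(\dd,\pi)|=1$ if $\pi=\pi(\phi,\epsilon)$ with $\epsilon$ invariant, and $C(\dd,\pi)=0$ otherwise.

Apply Proposition 2.6 with $|\Sigma|=2l$, and with $J_v=J$ and $\pi_v=\pi$ for all $v$. Put $w_\dd=C(\dd,\pi)^2$. If $\pi$ is not in the packet, we get $\sum_\dd w_\dd^l=0$ for all $l\geq1$, so all the $w_\dd$ vanish. If it is in the packet, we get $|\sum_\dd w_\dd^l|=2^{|J|}$ for all $l\geq1$. The power series of $\sum_\dd w_\dd X/(1-w_\dd X)$ then has radius of convergence $1$, so $|w_\dd|\leq1$ for all $\dd$. The case $l=1$ forces $|w_\dd|=1$. This proves (1).

It remains to show, for $\pi=\pi(\phi,\epsilon)$ with $\epsilon$ invariant, that

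(2) $C(\dd,\pi)=\epsilon(\alpha^\dd)C(0,\pi)$.

Suppose first that there is a single block. Then $\epsilon(-1)=\epsilon(\alpha)^g$. If $g$ is even, $\pi$ is a representation of the split form, and we may apply Proposition 2.6 with $|\Sigma|=1$. It gives $|C(0,\pi)+C(1,\pi)|=1+\epsilon(\alpha)$. Together with (1), this is (2).

If $g$ is odd, the flip replaces $(\lambda,r,h)$ by a conjugate of $(\lambda,-r,(-1)^mh)$. Put $u=y^ax^{-b}$ and $\gamma=y^mx^{-k}$. By 1.3(3), the flip multiplies the expression 1.4(1) by $(-1)^{\kappa(\gamma)+m\kappa(u)}$. Since $x=u^m\gamma^{-a}$ and $a$ is odd, this sign is $(-1)^{\kappa(x)}$. On the form which carries $\pi$, it equals $\epsilon(-1)=\epsilon(\alpha)$. So (2) holds for a single block.

In general, take $\Sigma=\{v_0\}\cup\{v(j);\,j\in J\}$, with $J_{v_0}=J$ and $J_{v(j)}=\{j\}$. Let $\phi_j$ be the parameter on $V_j$, and let $\epsilon_j$ be the pull-back of $\epsilon$ to its group of components. At $v(j)$, the parameters of the $\dot\mu_i$ with $i\neq j$ are unramified and symplectic, so each preserves two complementary Lagrangians. Hence Lemma 2.3 applies at $v(j)$, with $V_0=V_j$. The parameter $\phi'_j$ on the isotropic part is a sum of characters and does not depend on $\dd$.

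Put $\pi_{v_0}=\pi$ and $\pi_{v(j)}=\pi^{GL}(\phi'_j)\rtimes\pi(\phi_j,\epsilon_j)$, which is irreducible by 1.3(1). By Lemma 2.3 and the case of one block, $C_{v(j)}(\dd,\pi_{v(j)})$ is the product of $\epsilon(\alpha_j)^{d_j}$ with a constant of absolute value $1$. The character attached to $\pi_{v(j)}$ takes the value $\epsilon(\alpha_j)$ on $\alpha_{j,v(j)}$, and the value $1$ on $\alpha_{i,v(j)}$ for $i\neq j$. Also $\epsilon(-1)\prod_j\epsilon_j(-1)=1$, so the number of non-split forms is even. Proposition 2.6 now gives
$$\Big|\sum_\dd C(\dd,\pi)\epsilon(\alpha^\dd)\Big|=2^{|J|}.$$
By (1), all the terms of this sum are equal. This is (2), and we take $\tilde\pi_\epsilon=C(0,\pi)\tilde\pi$. $\square$

\subsection{The character identities}

We now allow any $m\geq1$ and $k\in\Z$.

\stm{Proposition}{For $(\lambda,s,t)\in\En(m,k)$, there are unique extensions $\tilde\pi(\lambda,s,\epsilon;t)$ of the $\pi(\lambda,s,\epsilon)$, for $\epsilon$ invariant, such that
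$$\Xi_{\lambda,s,t}=\sum_\epsilon\Theta_{\tilde\pi(\lambda,s,\epsilon;t)}$$
on the regular set of $X(m,k)$. They are unitary. If $(\lambda,s,t')\in\En(m,k)$, then $\tilde\pi(\lambda,s,\epsilon;t')=\epsilon(t't^{-1})\tilde\pi(\lambda,s,\epsilon;t)$. If $m$ divides $k$, they are given by $y\mapsto\epsilon(ts^{-k/m})\pi(\lambda,s,\epsilon)(yx^{-k/m})$, where $x=\omega^e\sigma^m$.}

Proof. Uniqueness follows from linear independence of characters. Replacing $F$ by $F_d$, we may assume $\gcd(m,k)=1$. If $m=1$, the statement is 1.4(2), through $\beta(x,y)=(x,yx^{-k})$.

Assume $m\geq2$ and fix $\phi=(\lambda,s)$. Let ${\cal T}$ be the set of $t$ such that $(\lambda,s,t)\in\En(m,k)$, supposed non-empty. Put $Z=Z(\lambda,s)$, and let $\bar{\bf Z}$ be the group of coinvariants of $t$ in ${\bf Z}(\lambda,s)$. We show that

(1) if $t,t'\in{\cal T}$ and $t't^{-1}$ has trivial image in $\bar{\bf Z}$, then $\Xi_{\lambda,s,t}=\Xi_{\lambda,s,t'}$.

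Conjugating $t'$ by $Z$ does not change its function, so we may assume $t'\in Z^0t$. The elements $t$ and $t'$ act on $Z^0$ by semisimple automorphisms, so each preserves a Borel pair. After conjugation by $Z^0$ they preserve the same pair, with torus $T_Z$ say, and then $t'\in T_Zt$. After conjugation by $T_Z$ we have $t'\in T'_Zt$, where $T'_Z$ is the neutral component of the fixed points of $t$ in $T_Z$. The torus $T'_Z$ commutes with $\lambda$, $s$, $t$ and $t'$. Let $V_0$ be its space of fixed vectors, and let $V_1$ be the sum of the weight spaces which are positive on a generic cocharacter. Since $t=t'$ on $V_0$, Lemma 2.3 gives (1).

We next construct a convenient element of ${\cal T}$. Write $V=V^{sp}\oplus V^{rest}$, where $V^{sp}$ is the sum of the isotypic components of $\phi$ of symplectic type.

Let $\rho$ be an irreducible constituent of $V^{sp}$, and let $Gal(E/F_g)$ be the stabilizer of its class. By Schur's lemma, there is a symplectic operator $A$ with $A\rho(w)A^{-1}=\rho(\Phi^gw\Phi^{-g})$, and $\rho(\Phi^m)=(-1)^eA^{m/g}$ for some $e$. Define $\mu$ over $F_g$ by $\mu=\rho$ on $I\times SL(2;\C)$ and $\mu(\Phi^g)=A$. Then $(g,\mu,e)$ is a block, and its parameter over $E$ is the sum of the Galois orbit of $\rho$. Its element $\alpha$ maps to the generator of ${\bf Z}(\lambda,s)$ attached to $\rho$. The class of $\phi$ is Galois invariant. So $V^{sp}$ is an orthogonal sum of such blocks, and their elements $\alpha$ generate $\bar{\bf Z}$.

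On $V^{rest}$, keep the triple $(\lambda,r,h)$ defined by any element of ${\cal T}$. It is an orthogonal sum of blocks with $g=1$ and of a part $V_1\oplus V_1^*$ as in 2.3.

We obtain in this way a family of blocks, and elements $t_\dd\in{\cal T}$. The parameter $\phi_1$ on $V_1$ has no symplectic constituent. By Lemma 2.7, Lemma 2.3, 1.3(1) and 2.4(1), there are unitary extensions $\tilde\pi_\epsilon$ such that
$$\Xi_{\lambda,s,t}=\sum_\epsilon\epsilon(tt_0^{-1})\Theta_{\tilde\pi_\epsilon}$$
whenever $t$ is one of the $t_\dd$. If there is no block, Lemma 2.3 alone gives this. The elements $t_\dd t_0^{-1}$ cover $\bar{\bf Z}$, so (1) extends the formula to all $t\in{\cal T}$. We put $\tilde\pi(\lambda,s,\epsilon;t)=\epsilon(tt_0^{-1})\tilde\pi_\epsilon$. $\square$

\section{The involution}

\subsection{The exchange of the two elements}

For $(\lambda,s,t)\in\En(m,k)$, put $\Pi(\lambda,s,t)=\sum_\epsilon\tilde\pi(\lambda,s,\epsilon;t)$. For $(m,k)=(1,0)$ this agrees with 1.4.

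\stm{Theorem}{Let $\beta\in GL(2;\Z)$ satisfy $\beta(m,k)=(m',k')$, with $m,m'\geq1$. Then, on $\En(m,k)$,
$$Res\circ\Pi=Sh_\beta\circ Res\circ\Pi\circ\beta.$$}

Proof. If $(x,y)\in X_\K(m,k)$, then $\beta(x,y)\in X_\K(m',k')$. For a regular pair, Proposition 2.8 and 1.4(3) give
$$\Theta_{\Pi(\lambda,s,t)}(x,y)=\Xi_{\lambda,s,t}(x,y)=\Xi_{\beta(\lambda,s,t)}(\beta(x,y))=\Theta_{\Pi(\beta(\lambda,s,t))}(\beta(x,y)).$$
We conclude by Lemma 1.2. $\square$

\medskip

With Proposition 2.8, this proves Theorem A. Its first formula is the case $\beta(x,y)=(y,x)$. Its second is the case $s^m=1$ of the identity
$$(1)\qquad Res\,\Pi(\lambda,s,h)=Sh_m\,Res\,\Pi(\lambda,s^mh,s),$$
which holds for all $(\lambda,s,h)\in\En(1,0)$ and all $m\geq1$. We also obtain
$$(2)\qquad Tw\,Res\,\Pi(\lambda,s,h)=Res\,\Pi(\lambda,sh,h).$$
The proof of (2) uses only Section 1.

\subsection{The sign $\Omega$}

From now on the triples lie in $\En(1,0)$ unless otherwise stated. Let $\tau$ be an irreducible self-dual smooth representation of $I$ whose class is fixed by $\Phi$. It has two extensions to $W_F$ which preserve its bilinear form. Fix one of them, $\rho_\tau$, and take it trivial if $\tau$ is trivial. The other is $\eta_F\rho_\tau$.

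Let $V^0=\oplus_\tau\tau\otimes M_\tau$ be the sum of the isotypic components of $\lambda|_I$ of these types, and let $V^1$ be its orthogonal. On $V^0$, put $s_*=\oplus_\tau\rho_\tau(\Phi)\otimes1$, an element of finite order, and write $s=s_*s_0$. Both $s_0$ and the centralizer of $\lambda$ act on $V^0$ through the spaces $M_\tau$, so they commute with $s_*$. Hence $s^\circ=s_0\oplus1_{V^1}$ is central in $Z(\lambda,s)$.

For $\pi=\pi(\lambda,s,\epsilon)$, put $\Omega(\pi)=\epsilon(s^\circ)$. Write $[i]$ for the irreducible representation of $SL(2;\C)$ of dimension $i$. Then
$$(1)\qquad\Omega(\pi)=\prod\epsilon(\eta_F\rho_\tau\otimes[i])^{mult(\eta_F\rho_\tau\otimes[i])},$$
the product being over the symplectic constituents of the parameter which have this form.

Let ${\cal R}\subset{\cal C}(1,0)$ be the span of the $Res\,\pi$, where $\pi$ runs over all irreducible representations of $G_{1,0}$ and $G_{1,1}$.

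\stm{Lemma}{The sign $\Omega(\pi)$ depends only on the Bernstein component of $\pi$. There is a linear involution $\Omega$ of ${\cal R}$ such that $\Omega\,Res\,\pi=\Omega(\pi)Res\,\pi$ for every irreducible tempered $\pi$.}

Proof. Let $\pi_c$ be the component of the cuspidal support of $\pi$ on the orthogonal factor of its Levi subgroup. It depends only on the Bernstein component. We show by induction on $n$ that $\Omega(\pi)=\Omega(\pi_c)$.

If $\pi$ is not discrete, it occurs in a representation $\pi^{GL}(\phi_1)\rtimes\pi(\phi_0,\epsilon_0)$ with $\phi_1\neq0$. By 1.3(1) and formula (1), $\Omega(\pi)=\Omega(\pi(\phi_0,\epsilon_0))$.

Suppose that $\pi=\pi(\phi,\epsilon)$ is discrete but not cuspidal. Then $Jac\,\pi\neq0$, where $Jac$ extracts from a Jacquet module the part on which the linear factor acts by a suitable cuspidal representation $\pi^{GL}(\rho)|\det|^{(i-1)/2}$, with $\rho$ bounded. For a discrete parameter $\psi$, the distribution $Jac\,\Theta^{st}_\psi$ is zero unless $i\geq2$ and $\psi$ contains $\rho\otimes[i]$. In that case it is the stable character of the parameter obtained by replacing $\rho\otimes[i]$ by $\rho\otimes[i-2]$ (\cite{X} Lemma 7.2).

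Transfer commutes with Jacquet modules. So $\phi$ contains $\rho\otimes[i]$, and $Jac\,\Pi(\phi,h)=\Pi(\phi^\flat,h^\flat)$ for every $h$ in the centralizer of $\phi$. Here $\phi^\flat$ is the shortened parameter, and $h^\flat$ acts on its summands by the same signs as $h$. If $\pi(\phi^\flat,\epsilon^\flat)$ occurs in $Jac\,\pi$, Fourier inversion gives $\epsilon(h)=\epsilon^\flat(h^\flat)$ for all $h$. The choice $h=s^\circ$ gives $\Omega(\pi)=\Omega(\pi(\phi^\flat,\epsilon^\flat))$. This proves the first assertion.

Define $\Omega$ on all irreducible representations by $\pi\mapsto\Omega(\pi_c)\pi$. It remains to see that the kernel of $Res$ is stable under the projections onto Bernstein components. We have $Res\,\Pi=0$ if and only if the character of $\Pi$ vanishes on the compact elements. By the abstract Selberg principle (\cite{BB}, see also \cite{Da}), the rank of a finitely generated projective module $P$ is represented in the cocenter by a function supported on the compact elements. So $Res\,\Pi=0$ implies $\dim Hom(P,\Pi)=0$ for all such $P$. The converse follows by taking $P$ compactly induced from a compact open subgroup. The Bernstein components of $P$ are again finitely generated and projective, which gives the stability. $\square$

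\medskip

{\bf Remark.} In depth zero, $\Omega$ acts on each finite group separately. Take $p$ odd, and let $\rho$ be an irreducible representation of a reductive quotient $SO(2n'+1)\times O(2n'')$. Choose a Levi subgroup on which $\rho$ has a non-zero Jacquet module and whose orthogonal factor is as small as possible. Let $\rho_0$ be a constituent of that module on the orthogonal factor. Then $\rho_0$ is cuspidal, and its compact induction is an irreducible cuspidal representation $\pi_0$ (\cite{MP} Proposition 6.6). By \cite{MP} Proposition 6.7, every $\pi$ which contains $\rho$ has $\pi_c=\pi_0$. So $\Omega$ multiplies the character of $\rho$ by the sign $\Omega(\pi_0)$.

\subsection{The involution over $F$}

Let $\En_{quad}$ be the set of $(\lambda,s,h)\in\En(1,0)$ with $s_0^2=1$. Write $s=s_*s_0\oplus s_1$ and $h=h_0\oplus h_1$ along $V^0\oplus V^1$. Define an involution of $\En_{quad}$ by
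$${\cal F}(\lambda,\ s_*s_0\oplus s_1,\ h_0\oplus h_1)=(\lambda,\ s_*h_0\oplus s_1,\ s_0\oplus h_1).$$

\stm{Theorem}{(i) The space ${\cal R}$ is spanned by the $Res\,\Pi(\lambda,s,h)$ with $(\lambda,s,h)\in\En_{quad}$ and $s$ of finite order. It is stable under $Tw$.

(ii) The operator $\mathfrak F=Tw\circ\Omega\circ Tw$ is an involution of ${\cal R}$, and on $\En_{quad}$
$$\mathfrak F\circ Res\circ\Pi=Res\circ\Pi\circ{\cal F}.$$

(iii) Suppose that $V=V^0$ and $s_0^2=1$, and that $m$ is even with $s_*^m=1$. Then $(\lambda,s_0,s_*)\in\En(m,1)$, and for every $\epsilon$
$$\mathfrak F\,Res\,\pi(\lambda,s,\epsilon)=Sh_m\,Res\,\tilde\pi(\lambda,s_0,\epsilon;s_*).$$}

Thus in case (iii), as for Lusztig's involution, the image of an irreducible character is the Shintani descent of an irreducible character.

\medskip

Proof. By the Langlands classification and 1.3(1), the Grothendieck group is spanned by representations induced from essentially discrete series of linear groups and from a tempered representation whose parameter has only symplectic constituents. Unramified twists of the linear factors do not change $Res$. We may therefore assume that their parameters have finite image on $W_F$, and that they have the form $\rho_\tau\otimes[i]$ whenever their inertial type is one of the $\tau$ of 3.2. The induced representation is then a sum of representations $\pi(\lambda,s,\epsilon)$ with $s$ of finite order and $s_0^2=1$. Every element of ${\bf Z}(\lambda,s)$ is represented by an $h$ with $h^2=1$. So Fourier inversion gives the first assertion of (i). The second follows from 3.1(2).

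By 3.1(2), $Tw$ corresponds through $Res\circ\Pi$ to $(s,h)\mapsto(sh,h)$. By Lemma 3.2, $\Omega$ corresponds to $(s,h)\mapsto(s,s^\circ h)$. Both maps preserve $\En_{quad}$. On $V^0$, the three successive operations give
$$(s_0,h_0)\mapsto(s_0h_0,h_0)\mapsto(s_0h_0,s_0)\mapsto(h_0,s_0).$$
On $V^1$, they give
$$(s_1,h_1)\mapsto(s_1h_1,h_1)\mapsto(s_1h_1,h_1)\mapsto(s_1,h_1).$$
This proves the identity of (ii). With (i), it shows that $\mathfrak F^2=1$.

In case (iii) we have $Z(\lambda,s)=Z(\lambda,s_0)$, and $s_*$ centralizes this group. For $h$ in it with $h^2=1$, part (ii) and 3.1(1) give
$$\mathfrak F\,Res\,\Pi(\lambda,s,h)=Res\,\Pi(\lambda,s_*h,s_0)=Sh_m\,Res\,\Pi(\lambda,s_0,s_*h).$$
By Proposition 2.8, $\Pi(\lambda,s_0,s_*h)=\sum_\epsilon\epsilon(h)\tilde\pi(\lambda,s_0,\epsilon;s_*)$. Fourier inversion in $h$ finishes the proof. $\square$

\subsection{The case of unipotent reduction}

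Suppose that $p>6n+4$ and that $\lambda$ is trivial on $I$. Then $V=V^0$, $s_*=1$ and ${\cal F}(\lambda,s,h)=(\lambda,h,s)$. Lusztig's parametrization, which is the one used in \cite{W1}, satisfies the endoscopic identities (\cite{W1} 2.1 and \cite{W2}). It therefore coincides with that of 1.3.

We use the notation of \cite{W1}, except that its restriction map is written $Res^{par}$. Let $Res_0$ be the part of our map $Res$ which concerns the reductive quotients of the groups $K^\pm_{n',n''}$. It differs from $Res^{par}$ by the sign $(-1)^e$. Formula 1.7(4) of \cite{W1}, with the values of the signs given in that paragraph, says that
$$Res^{par}\circ D=(-1)^n\,{\bf D}\circ Res_0,$$
where ${\bf D}$ is an alternating sum of composites of Harish-Chandra restriction and induction.

For a parabolic subgroup ${\bf P}$ of ${\bf K}_0$ with Levi quotient ${\bf M}$, induction is pull-back followed by push-forward along the maps of groupoids of commuting pairs given by ${\bf M}\leftarrow{\bf P}\to{\bf K}_0$. Restriction is its adjoint. These maps commute with $(x,y)\mapsto(xy,y)$, and $Tw$ is unitary, so ${\bf D}$ commutes with $Tw$. The involution $D$ preserves cuspidal supports, so it commutes with $\Omega$. Hence Theorem 3.3(ii) remains true with $Res^{par}\circ D$ in place of $Res$. By the definition of the involution $\mathfrak F^{par}$ in \cite{W1} 2.3, this means that
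$$\mathfrak F^{par}=Tw\circ\Omega\circ Tw\qquad\text{on }{\cal R}^{par,glob}.$$
With Lemma 3.2 and Theorem 3.3, this completes the proof of Theorem B.

Theorem 2.7 of \cite{W1} is thereby equivalent to the identity ${\cal F}^{par}=Tw\circ\Omega\circ Tw$ on that space, in which all the operators are defined on the finite groups. In particular, by that theorem, $\mathfrak F$ extends Lusztig's involution.

\bigskip

{\bf Index of notation}

\medskip

$A_h$ 2.1; $a,b$ 2.2; $\alpha_j$, $\alpha^\dd$ 2.4; ${\cal C}(m,k)$ 1.2; $C(\dd,\pi)$ 2.4; $\Delta_h$ 1.4; $\tilde\Delta_h$ 2.1; $\En(m,k)$ 1.3; $\En_{quad}$ 3.3; $\eta_K$ 1.3; ${\cal F}$, $\mathfrak F$ 3.3; ${\cal G}$, $G_{m,e}$ 1.1; $\K$, ${\bf K}_i$ 1.2; $\kappa$ 1.1; $\nu$ 2.1; $\omega$ 1.1; $\Omega$ 3.2; $\Pi(\lambda,s,t)$ 1.4 and 3.1; $\tilde\pi(\lambda,s,\epsilon;t)$ 2.8; $R$, $\tilde R_z$ 2.1; ${\cal R}$ 3.2; $Res$ 1.2; $s_*$, $s_0$, $s^\circ$ 3.2; $Sh_\beta$, $Sh_m$ 1.2; $\Theta_{\tilde\pi}$ 1.1; $\Theta^{st}$ 1.3; $Tw$ 1.2; $V^0$, $V^1$ 3.2; $X(m,k)$ 1.1; $\Xi$ 1.4; $Z_j(\lambda)$, $Z(\lambda,s)$, ${\bf Z}(\lambda,s)$ 1.3.

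\end{document}
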